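\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\lev}{\operatorname{lev}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The quadratic Yoccoz inequality]{The quadratic Yoccoz inequality\\ and the size of the limbs of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Milnor's conjecture that the $p/q$-limb of the Mandelbrot set has diameter $O(1/q^2)$. More precisely, the diameter is comparable to $\min(p,q-p)/q^3$, with absolute constants. This follows from a sharp form of the Pommerenke--Levin--Yoccoz inequality, in which the radius $O(1/q)$ is replaced by $O(1/q^2)$ for all rotation numbers. The proof turns the uniform \emph{a priori} bounds for neutral quadratic polynomials into control of the external rays of nearby maps with a repelling fixed point.
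\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let
\[f_\tau(z)=z^2+c,\qquad c=\lambda/2-\lambda^2/4,\qquad \lambda=e^{2\pi i\tau},\]
so that $\alpha=\lambda/2$ is a fixed point with multiplier $\lambda$. Real values of $\tau$ trace the main cardioid of the Mandelbrot set $\mathcal M$. The limb $L_{p/q}$ is attached at $\tau=p/q\in(0,1)$. Outside the cardioid and the ray $[1/4,\infty)$, we regard $\tau$ as the holomorphic function of $c$ with $\Re\lambda<1$, $0<\Re\tau<1$ and $\Im\tau<0$.

Dudko and Lyubich \cite{DL1} established \emph{a priori} bounds that are uniform along the cardioid. With Luo \cite{DLL}, they extended them to $\psi^\bullet$-quadratic-like Siegel maps. All these bounds concern neutral maps. In this paper we use them on the repelling side of the cardioid, and determine the size of every limb.

\subsection{The Yoccoz inequality}
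By the inequality of Pommerenke, Levin and Yoccoz \cite{Po,Le1,H}, the $\tau$-image of $L_{p/q}$ lies in a disk of radius $O(1/q)$ tangent to $\R$ at $p/q$. Hence $\diam L_{p/q}=O(1/q)$. Milnor \cite{Mi} conjectured that the correct bound is $O(1/q^2)$.

\begin{thm}[Size of the limbs]\label{thm:limbs}
There is an absolute constant $C$ such that, for every reduced fraction $p/q\in(0,1)$,
\[\frac{\min(p,q-p)}{Cq^3}\ \le\ \diam L_{p/q}\ \le\ \frac{C\min(p,q-p)}{q^3}.\]
\end{thm}

We deduce this from a statement about multipliers. Let $G$ be the Green function of $f_\tau$. We call $t(z)=-\log_2G(z)$ the \emph{escape time} of $z$, so that $t(f_\tau(z))=t(z)-1$. We write $t(\tau)$ for the escape time of the critical value. The \emph{truncated wake} $\WW_{p/q}$ is the part of the open $p/q$-wake where $t(\tau)>q$. In the $c$-plane it is a Jordan domain whose closure contains $L_{p/q}$.

\begin{thm}[Quadratic Yoccoz inequality]\label{thm:main}
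There is an absolute constant $C$ such that every $\tau\in\overline{\WW_{p/q}}$ satisfies
\[\Big|\tau-\frac pq\Big|^2\le \frac{C}{q^2}\,|\Im\tau| .\]
Equivalently, $\log\lambda$ lies in a disk of radius $\pi C/q^2$ tangent to the imaginary axis at $2\pi ip/q$.
\end{thm}

The order $1/q^2$ is optimal for every $p/q$; see Lemma~\ref{lem:center}.

\subsection{Earlier work}
Kapiamba \cite{Ka} proved a quadratic Yoccoz inequality in the near-parabolic setting, in particular for the limbs $L_{1/q}$. He used Lavaurs maps and near-parabolic renormalization. Near Siegel parameters of periodic type, pacman renormalization gives the scaling of satellite components and of certain small copies of $\mathcal M$ \cite{DLS,DL2}. Levin \cite{Le2} bounded limbs of other hyperbolic components by extending the multiplier map. We refer to \cite{Du} for the place of such questions in the renormalization program.

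Our input from neutral renormalization is collected in Theorem~\ref{thm:input}. It consists of the bounds of \cite{DL1} and the bubble bounds of Dudko and Lim \cite{DLim}. Hyperbolicity of renormalization is not used.

\subsection{Outline of the paper}
In Section~\ref{s:motion} we show that the first $K$ iterates move holomorphically at distance $\varepsilon/K^2$ from the cardioid.

In Section~\ref{s:rays} we locate the external rays that land on a Siegel disk, uniformly in the rotation number. This is a counterpart for rays of the complex bounds in \cite{Ya,DLimL}.

Section~\ref{s:thick} treats fractions whose last partial quotients are bounded. If $q^2|\tau-p/q|\le M^2$, we cut one period of a ray into $O(M\log^2M)$ pieces that lift with bounded distortion to the quotient torus at $\alpha$. An area estimate then improves $M^2$ to $O(M\log^2M)$.

Section~\ref{s:parab} treats fractions whose last partial quotient is large. If $\tau$ is too far from $p/q$, then a ray that should land at $\alpha$ is trapped away from it. As in \cite{Ka}, we follow rays through a parabolic gate. Here the estimates have to be uniform over all parabolic parameters of the cardioid.

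The two cases are combined in Section~\ref{s:proof}.

\section{Holomorphic motions near the cardioid}\label{s:motion}

After fixing conventions, we bound from below the multiplier of $\alpha$ at the center of a hyperbolic component. The motions that we need follow from this bound.

\subsection{Conventions}\label{ss:conv}
We write $c_j=f^j(0)$, and $R_\phi(s)$ for the point of the ray of angle $\phi$ with escape time $s$. The B\"ottcher coordinate is univalent where $t(z)<t(\tau)+1$. Constants implicit in $O(\cdot)$, $\lesssim$ and $\asymp$ are absolute unless stated otherwise.

We use the following standard facts \cite{GM,BS}. In the open $p/q$-wake, the $q$ rays with rotation number $p/q$ are unbroken and land at $\alpha$. Their angles cut the circle into arcs of lengths $2^j/(2^q-1)$, $0\le j<q$, ordered as an orbit of the rotation by $p/q$. The shortest arc $(\phi_-,\phi_+)$ gives the angles of the wake. The periodic preimages of $\phi_+$ and $\phi_-$ are $\phi_+/2$ and $\phi_-/2+1/2$. For Farey neighbors $p'/n<p/q$, with $\phi_+(0/1)=0$,
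\begin{equation}\label{eq:gap}
\phi_-(p/q)-\phi_+(p'/n)=\frac1{(2^q-1)(2^n-1)}.
\end{equation}

The Koebe theorem and the compactness of normalized Blaschke products of bounded degree give the \emph{distortion principle}. Let $g\colon U'\to U$ be a proper map of degree at most $d$ between simply connected domains. Let $X\subset U$ be connected, of hyperbolic diameter at most $d$, and let $X'$ be a component of $g^{-1}(X)$. Then, with constants depending on $d$:
\begin{itemize}
\item $X'$ has bounded hyperbolic diameter;
\item a Euclidean neighborhood of $X'$ of radius $\gtrsim\diam X'$ maps into the hyperbolic $1/d$-neighborhood of $X$;
\item $\diam X'\lesssim\diam Y'$ for every connected $Y'\subset X'$ whose image has hyperbolic diameter at least $1/d$.
\end{itemize}

\subsection{Centers}

\begin{lem}\label{lem:center}
If $0$ has period $n$ under $f_\tau$, then $-\Im\tau\gtrsim n^{-2}$.
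\end{lem}

\begin{proof}
The point $\alpha$ is repelling. Let $E$ consist of $\infty$ and the cycle of $0$. Among the simply connected domains that contain $\alpha$ and avoid $E$, let $\Omega$ have the largest conformal radius at $\alpha$. By the solution of Chebotarev's problem (see \cite[\S23]{St}), the complement of $\Omega$ is a tree with all its leaves in $E$. If we count the points of $E$ as vertices, it has at most $2n$ edges. The Riemann map $\varphi\colon(\D,0)\to(\Omega,\alpha)$ sends two arcs of equal length $|e|$ onto each edge $e$, and identifies them by a map $w\mapsto\mathrm{const}/w$.

For each $e$ choose one of the two arcs. Take the disk orthogonal to $\partial\D$ that cuts out the middle half of this arc, and call its part outside $\overline\D$ a \emph{cap}. Let $\D^*$ be the union of $\D$ and these disks. Then $\varphi$ extends to $\D^*$ and maps the caps onto disjoint subsets of $\Omega$. The logarithm of the conformal radius $r^*$ of $\D^*$ is the mean of its Green function over $\partial\D$. By monotonicity, it is at least the sum of the corresponding quantities for single caps. Hence
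\[\log r^*\gtrsim\sum|e|^2\gtrsim 1/n .\]

Let $g$ be the branch of $f^{-n}$ on $\Omega$ that fixes $\alpha$. Suppose that $g$ extends across an edge $e$. Then a Jordan curve in $\Omega\cup e$ that crosses $e$ once lifts homeomorphically under the polynomial $f^n$. So $g$ extends univalently over the subtree inside this curve. Adding all such subtrees to $\Omega$, we obtain a simply connected domain $\Omega^*$ on which $g$ is univalent. The set $g(\Omega^*)$ avoids $E$, because all points of $E$ are critical for $f^n$.

The map $g\circ\varphi$ continues to $\D^*$. It sends the caps of the remaining edges onto disjoint domains outside $g(\Omega^*)\cup E$, each attached to $g(\Omega^*)$ along one arc. Thus $g\circ\varphi(\D^*)$ lies in a simply connected domain that avoids $E$. By the Schwarz lemma and the extremality of $\Omega$, we get $|\lambda|^{-n}r^*\le1$.
\end{proof}

\begin{lem}\label{lem:noescape}
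There is $\varepsilon_0>0$ such that, if $K\ge1$ and $\Im\tau>-\varepsilon_0/K^2$, then $c_1,\dots,c_K\ne0$ and $t(\tau)>K$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:center}, the function $c_j^2/c$ omits $0$ and $-1$ on a half-plane $\Im\tau>-2\varepsilon/j^2$. It is bounded by $16$ on $\R$. By Schottky's theorem, $|c_j|=O(1)$ for $\Im\tau>-\varepsilon/j^2$. Take $j=K+O(1)$.
\end{proof}

Consequently, on such a half-plane, precritical points of generation $O(K)$ and points with escape time $O(K)$ move holomorphically, and they are avoided by $c_1,\dots,c_{2K}$.

\subsection{Motions}

\begin{lem}\label{lem:motion}
Let $\tau_*\in\R$ and $K,D\ge1$. Suppose that for each $1\le i\le2K$ the map $f_*=f_{\tau_*}$ has precritical points $y\neq y'$ of generation at most $DK$ such that
\[|c_i-y|\le D|y-y'|\le D^2|c_i-x|\]
for $x=\alpha$ and for $x=c_j$, $j\le 2K$, $j\ne i$. Then for $|\tau-\tau_*|<\varepsilon(D)/K^2$ there are quasiconformal maps $h_0,\dots,h_K$ of $\C$, with dilatation $1+O_D(K^2|\tau-\tau_*|)$, such that
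\[f_\tau\circ h_{j+1}=h_j\circ f_* .\]
All of them respect $\alpha,c_1,\dots,c_K$ and the B\"ottcher coordinates on $\{t\le K\}$. The maps $h_j$ with $j\ge1$ are odd.
\end{lem}

\begin{proof}
For $x\in\{\alpha,c_1,\dots,c_{2K}\}$, the function $(x-y)/(y'-y)$ omits $0,1,\infty$ on a disk of radius $\asymp_DK^{-2}$ around $\tau_*$. On a definitely smaller disk it is almost constant in the spherical metric. Hence these points $x$ do not collide there. Extend their motion, together with the motion of $\{t\le K\}$, to a holomorphic motion $h_0$ of $\C$. Define $h_j$ by lifting.
\end{proof}

\section{External rays of Siegel polynomials}\label{s:rays}

In this section $f=f_\theta$, where $\theta=[0;a_1,a_2,\dots]$ has bounded type, and $Z$ is the Siegel disk. Constants do not depend on $\theta$. Theorem~\ref{thm:rays} says where a ray landing on $\partial Z$ is at a given escape time. It rests on an expansion estimate, Lemma~\ref{lem:expand}.

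\subsection{The bounds that we use}
Let $p_m/q_m$ be the convergents, with $q_{-1}=0$, and let $\ell_m=|q_m\theta-p_m|$. For an integer $k\ge0$, put $\lev k=m$ if $q_m\le k<q_{m+1}$.

Let $e_k\in\partial Z$ be the point with $f^k(e_k)=0$. Two rays land at $e_k$, and they bound a wake $W_k$. One ray lands at every other point of $\partial Z$ \cite{Pe}. A \emph{bubble} is the closure of a strict iterated preimage of $Z$. The \emph{primary} bubble $B_k$ is the one attached at $e_k$; thus $B_0=-\overline Z$.

We identify $\C\setminus\overline Z$ conformally with $\HH/\Z$, and write $\dist$ for its hyperbolic distance. Let $I_m(x)\subset\partial Z$ be an arc of combinatorial length $\ell_m$ with endpoint $x$. Let $|I_m(x)|$ be its length in $\partial\HH$.

\begin{thm}[\cite{DL1,DLim}]\label{thm:input}
The following hold with absolute constants.
\begin{enumerate}[label=(\alph*)]
\item Adjacent arcs of combinatorial length $\ell_m$ have comparable lengths. If $k<q_{m+1}$, then $|I_{m+1}(e_k)|\asymp|I_m(e_k)|$.
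\item The bubble $B_k$ lies within bounded hyperbolic distance of the vertical line over $e_k$. Its diameter in $\overline\HH$ is $\asymp|I_{\lev k}(e_k)|$.
\item Non-primary bubbles have bounded hyperbolic diameter.
\item In the $z$-plane, $\diam B_{q_m}\asymp|e_{q_m}|$, and $|e_{q_{m+l}}|\lesssim\kappa^l|c_{q_m}|$ for $l\ge1$ and some $\kappa<1$.
\end{enumerate}
\end{thm}

Item (a) consists of the real bounds for the external map; see \cite[Theorem 1.1]{DL1} and \cite{DLim}. Items (b), (c) and the first part of (d) are \cite[Theorem A]{DLim}. We have written (b) in the external coordinate, in which that theorem is proved. The last estimate holds because the points $0$, $c_{q_m}$, $e_{q_m}$ lie on the boundary of the pseudo-Siegel disk, a uniform quasicircle with a nest of tilings of bounded geometry \cite[\S11]{DL1}.

The \emph{top} of $B_k$ is the point over $e_k$ at height $|I_{\lev k}(e_k)|$. The inverse of $f$ lifts to univalent maps $g\colon\HH\to\HH$ with $g(z+2)=g(z)+1$. Each of them is real on one interval between consecutive lifts of $c_1$, and maps the two adjacent intervals onto lifts of $\partial B_0$. Compositions of these maps do not increase hyperbolic distances. By Koebe, they have bounded distortion on hyperbolic balls of bounded radius.

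\subsection{Depth}
All points below lie within bounded distance of $\{t\ge0\}$. The \emph{depth} $\dep z$ is the largest $m$ such that some arc of combinatorial length $\ell_m$ has harmonic measure at least $1/2$ as seen from $z$.

\begin{lem}\label{lem:depth}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\dist(z,z')\le D$, then $\dep z'=\dep z+O_D(1)$. The set $\{\dep\le m\}$ has hyperbolic area $O(q_{m+2})$.
\item A point $z$ is within distance $D$ of only $O_D(1)$ primary bubbles. If $B_k$ is one of them, then $z$ is within distance $O_D(1)$ of the top of $B_{k+q_l}$, for some $l=\dep z+O_D(1)$ with $l\ge\lev k+2$.
\item There is $D_0$ with the following properties. If $\dist(z,B_0)\ge D_0$, then $\dep z=\dep f(z)+O(1)$. If $\dist(z,B_k)\ge D_0$ for all $k$, then $\dep z=\dep f(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\ell_m\ge2\ell_{m+2}$, Theorem~\ref{thm:input}(a) shows that $|I_{m+l}(x)|/|I_m(x)|$ decays exponentially in $l$. So, up to $O(1)$, the depth is the last $m$ with $|I_m(\Re z)|\ge\Im z$. Changing the threshold $1/2$ also changes it by $O(1)$. On $\{\dep\le m\}$ we have $\Im z\gtrsim|I_{m+1}(\Re z)|$. This proves (i).

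For $l\ge\lev k$, consecutive lengths $|I_l(e_k)|$ are comparable. Hence the tops of the bubbles $B_{k+q_l}$ follow the vertical line over $e_k$ with bounded gaps. Bubbles of level at most $m$ have roots at combinatorial distance at least $\ell_m$ from each other. By (a) and (b), those that come near $z$ include $O_D(1)$ bubbles of each level, $O_D(1)$ bubbles of level below $\dep z$, and none of level above $\dep z+O_D(1)$. This proves (ii).

If $z$ is far from $B_0$, then Brownian motion from $z$ hits $B_0$ before $\partial Z$ with probability at most $0.01$. So the harmonic measure of an arc $J$ at $z$ differs from that of $f(J)$ at $f(z)$ by at most $0.01$. This gives the first claim of (iii).

Call the arcs between consecutive points $e_k$, $k<q_{m+1}$, tiles of level $m$. Their combinatorial lengths are $\ell_m$ and $\ell_m+\ell_{m+1}$. By (b), the geodesic over a tile is within bounded distance of the two bubbles at its endpoints. So if $z$ is far from all primary bubbles, every tile has harmonic measure at most $0.01$ or at least $0.99$. Let $m$ be the last level with a tile of the second kind. Then some arc of length $\ell_m$ has measure at least $0.98$, and all arcs of length $\ell_{m+1}$ have measure at most $0.03$. Thus $z$ and $f(z)$ both have depth $m$.
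\end{proof}

\begin{lem}\label{lem:height}
If $k\le s$, $t(z)\le s$ and $\dist(z,B_k)\le D$, then $\dep z\le\lev s+O_D(1)$.
\end{lem}

\begin{proof}
Put $Q=q_{\lev s+1}>s$. We claim that a disk $\Delta$ around $0$ of radius $\asymp|c_Q|$ contains none of $c_1,\dots,c_Q$ and no point with $t\le Q$.

Consider first the attracting parameter $\tau=\theta+i/Q^2$. The Koenigs map is a branched covering of $\C$ by the basin, with simple critical points. In the logarithmic coordinate, normalized to vanish at the critical point, its critical values lie in the lattice $\Z+\tau\Z$. Nonzero vectors of this lattice have length $\gtrsim1/Q$. So a disk of radius $\asymp1/Q$ lifts with degree two to a neighborhood of $0$ that avoids $c_1,\dots,c_Q$. Let $\delta$ be the size of this neighborhood.

Let $v=Q\tau-p_{\lev s+1}$, so that $|v|\asymp1/Q$. The segment $[0,v]$ lifts into the linearization domain, to a path from $0$ to $c_Q$. Pulling this path back by $f^Q$, we get a lift of $[-v,0]$ that joins $0$ to a point $y$ with $f^Q(y)=0$. The distortion principle, applied along $[-v,v]$, gives $|y|\asymp|c_Q|\asymp\delta$.

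Let $x$ be one of $c_1,\dots,c_Q$ or a point with $t\le Q$. By Lemma~\ref{lem:noescape}, the function $x/y$ omits $0,1,\infty$ on a half-plane in which $\theta$ and $\theta+i/Q^2$ are at bounded hyperbolic distance. By Schottky's theorem, the bounds $|x|\gtrsim|y|\gtrsim|c_Q|$ persist at $\theta$. This proves the claim.

Now take $l$ as in Lemma~\ref{lem:depth}(ii), and suppose that $l-\lev s$ is large. By Theorem~\ref{thm:input}(d), the bubble $B_{q_l}$ lies in a very small central part of $\Delta$. The branch of $f^{-k}$ that sends $B_{q_l}$ to $B_{k+q_l}$ is univalent on $\Delta$. The Euclidean distance from $z$ to $B_{k+q_l}$ is $O_D(\diam B_{k+q_l})$. By Koebe, $z$ lies in the image of $\Delta$. Then $f^k(z)\in\Delta$, contrary to the claim.
\end{proof}

\subsection{Expansion}

\begin{lem}\label{lem:expand}
For every $D$ there is $\eta>0$ with the following property. Let $k\le s$, $0\le t(w)\le s$ and $\dist(w,B_k)\le D$. Then along every backward orbit $(w_j)$ of $w=w_0$, the hyperbolic derivative satisfies
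\[E(j):=\log\|Df^j(w_j)\|\ge\eta\,\big(\lev(s+j)-\lev s\big)-O_D(1).\]
\end{lem}

\begin{proof}
We may assume that $D\ge D_0$, and we let constants depend on $D$. The function $E$ is non-decreasing. Put $\mu(j)=\max\{\lev(s+j),\dep w_j\}$. By Lemma~\ref{lem:height}, $\mu(0)\le\lev s+O(1)$. We also have
\begin{equation}\label{eq:step}
\mu(j+1)\le\mu(j)+O(1).
\end{equation}
Indeed, Lemma~\ref{lem:height} applies if $w_{j+1}$ is near $B_0$, and Lemma~\ref{lem:depth}(iii) applies otherwise. Call $j$ \emph{good} if $w_j$ is within distance $D$ of a primary bubble.

\smallskip
\emph{Claim 1. There are $L$ and $\epsilon>0$ such that, if $i<j$ are good and $\mu(j)\ge\mu(i)+L$, then $E(j)-E(i)\ge\epsilon$.}

Put $u=j-i$, and suppose that $E(j)-E(i)$ is very small. Then a large hyperbolic ball around $w_j$ avoids $f^{-u}(\overline Z)$, and $f^u$ expands it by a factor of at most $2$. The ball meets bubbles $B_{k'}$ and $B_{k'+q_l}$ as in Lemma~\ref{lem:depth}(ii). So $k'\ge u$, and therefore
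\[l\ge\max\{\lev u,\dep w_j\}-O(1)\ge\mu(i)+L-O(1).\]
The bubble $B_{k'+q_l-u}$ has level at least $l$ and is within bounded distance of $w_i$. For large $L$ this contradicts Lemma~\ref{lem:depth}(ii).

\smallskip
\emph{Claim 2. If $i$ is good and no time in $(i,j]$ is good, then $E(j)-E(i)\ge\frac1{10}(\mu(j)-\mu(i))-O(1)$.}

By Lemma~\ref{lem:depth}(iii), the points $w_i,\dots,w_j$ have the same depth. Choose a point $b$ of a primary bubble near $w_i$, and let $\Delta$ be a ball of definite radius around it. Let $b_n\in\Delta_n$, $0\le n\le j-i$, be their pullbacks along the orbit. Each $\Delta_n$ contains a ball around $b_n$ of radius $\gtrsim e^{E(i)-E(j)}$.

If $b_n\in\Delta_{n'}$ with $n'>n$, then $f^{n'-n}(b)\in\Delta$. This happens for only $O(1)$ values of $n'-n$, because only $O(1)$ primary bubbles meet $\Delta$. So the balls of half the radius have bounded overlap. They lie in $\{\dep\le\mu(i)+O(1)\}$. Comparing areas,
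\[(j-i)\,e^{2E(i)-2E(j)}\lesssim q_{\mu(i)+O(1)}.\]
If $\mu(j)-\mu(i)$ is large, then $\mu(j)=\lev(s+j)$ and $j-i\gtrsim q_{\mu(j)}$. The claim follows from $q_{m+2}\ge2q_m$.

\smallskip
Starting from a good time $i$, go to the first good time $j$ with $\mu(j)\ge\mu(i)+L$. By Claim~1, $E$ increases by at least $\epsilon$. By \eqref{eq:step}, a large overshoot of $\mu(i)+L$ can only occur during the last run of times that are not good, and there Claim~2 applies. So $E(j)-E(i)\gtrsim\mu(j)-\mu(i)$. Repeat this, and use Claim~2 for the last, incomplete step.
\end{proof}

\subsection{Location of the rays}

\begin{thm}\label{thm:rays}
Let $x$ lie on a ray landing at $y\in\partial Z$, with $s\le t(x)<s+1$ for an integer $s\ge1$. Let $T$ be the component of $\partial Z\setminus\{e_0,\dots,e_{s-1}\}$ that contains $y$, or is adjacent to $y$ on the side of the ray. Then
\[\dep x\le\lev s+O(1)\qquad\text{and}\qquad\dist(x,B_k)=O(1)\]
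for an endpoint $e_k$ of $T$. Unless the two indices of the endpoints differ by some $q_m$, one can take $k$ to be the larger index.

If $a_i\le A$ for all $i\ge\lev s-4$, then $T$ has harmonic measure $\gtrsim_A1$ as seen from $x$.
\end{thm}

\begin{proof}
For $1\le i\le s$, let $x_i,y_i,T_i$ be the corresponding objects for $f^{s-i}(x)$. Lift the rays to $\HH$ so that $x_{i+1}=g_i(x_i)$, where $g_i$ is real at $y_i$.

First, $x_1$ is at bounded distance from the top of $B_0$ over an endpoint of $T_1$. To see this, let $\Lambda$ be the supremum of $|x'-y'|$ over all lifted rays landing on $\partial Z$, where $t(x')=1$ and $y'$ is the landing point. It is finite by compactness. The identity $g(z+2)=g(z)+1$ gives $\Lambda\le\Lambda/2+O(1)$.

Fix a point $b_0$ near the top of $B_0$ with $t(b_0)=1$. Let $b_k$ be its image under the branch that takes $B_0$ to $B_k$. By Lemma~\ref{lem:height}, $b_k$ is at bounded distance from the top of $B_k$.

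We shadow $x_i$ by points $u_i$ with $t(u_i)\le i$. Put $u_1=b_0$ and, as a rule, $u_{i+1}=g_i(u_i)$. We have $T_{i+1}=g_i(T_i)$ unless $c_1\in T_i$. In that case $c_1$ splits $T_i$, and only one part is kept. The indices of the endpoints are then $q_m-1$ and $k=q_{m-1}+jq_m-1$, with $1\le j\le a_{m+1}$. As long as the endpoint with the larger index $k$ is kept, $u_i=b_k$.

Suppose that this endpoint is discarded. Then $g_i(B_k)$ is a non-primary bubble attached to $B_0$. By Theorem~\ref{thm:input}(c), $u_{i+1}$ is at bounded distance from $B_0$. The new arc is $[e_0,e_{q_m}]$. It is not split again until it becomes $[e_{k'},e_{k'+q_m}]$, with $k'=q_{m+1}-1$. Until then the shadowing point stays near the bubble at the endpoint with the smaller index. At the end of this stretch it is near the top of $B_{k'}$, by Lemma~\ref{lem:height}. By Theorem~\ref{thm:input}(a), it is at bounded distance from $b_{k'+q_m}$. We replace it by $b_{k'+q_m}$ and continue.

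Thus $(u_i)$ is a backward orbit except for jumps of bounded length. There is at most one jump for each $m$, and it occurs at a time of level $m+O(1)$. By Lemma~\ref{lem:expand}, its length at time $s$ is $\lesssim e^{-\eta(\lev s-m)}$. Summing over $m$ gives $\dist(x,u_s)=O(1)$. Together with Lemma~\ref{lem:height}, this proves the first two assertions.

Suppose that the partial quotients are bounded by $A$. Then $b_k$ sees $T_i$, and both of its parts when it is split, with harmonic measure $\gtrsim_A1$. The harmonic measure of an interval does not decrease under a branch that is real on it. This proves the last assertion.
\end{proof}

\subsection{Charts}\label{ss:charts}
Let $\psi\colon\R\to\partial\HH$ send the combinatorial coordinate on $\partial Z$ to the external one. Extend $\psi$ to $\HH$ by the Beurling--Ahlfors formula, and use the linearizing coordinate of $Z$ on the lower half-plane. This gives a homeomorphism
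\[\Theta\colon\C/\Z\to\C\setminus\{\alpha\}.\]
Suppose that adjacent subintervals of $[x-r,x+r]$ of equal length have comparable $\psi$-images. Since $\partial Z$ is a quasicircle, it is removable, and $\Theta$ is uniformly quasiconformal on $D(x,r/4)$. It is therefore uniformly quasisymmetric on $D(x,r/8)$.

\section{Levels of bounded type}\label{s:thick}

Here we prove a self-improving estimate. The first partial quotients are arbitrary; only the last ones are assumed to be bounded.

\begin{thm}\label{thm:thick}
For every $A$ there is $C(A)$, and for every $M\ge2$ there is $N_0=N_0(A,M)$, such that the following holds. Let $p/q=[0;a_1,\dots,a_N]$, where $N\ge N_0$ and the last $N_0$ partial quotients are at most $A$. If $\tau\in\WW_{p/q}$ satisfies
\[t(\tau)\le(A+2)q\qquad\text{and}\qquad q^2|\tau-p/q|\le M^2,\]
then $q^2|\tau-p/q|\le C(A)\,M\log^2M$.
\end{thm}

In this section constants depend on $A$, but not on $M$. Put
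\[\theta=[0;a_1,\dots,a_N,1,1,\dots],\]
let $\Theta$ be the chart of $f_\theta$, and let $U(x,r)=\Theta(D(x,r))$ for $x\in\R/\Z$. The \emph{height} of a point is its imaginary part in this chart. All radii below are at most $e^{O(M)}/q$. We take $N_0$ so large that $\Theta$ is uniformly quasisymmetric on much larger scales. For $s\ge qe^{-O(M)}$, Theorem~\ref{thm:rays} then reads:
\begin{equation}\label{eq:cone}
\parbox{0.85\linewidth}{A ray of $f_\theta$ landing at $\Theta(y)$ lies in $U(y,O(1/s))$ after time $s$, and has height $\gtrsim1/s$ before time $s$.}
\end{equation}

\subsection{Pullbacks along the Siegel boundary}

\begin{lem}\label{lem:pull}
For every $j\ge0$, the component of $f_\theta^{-j}U(x,r)$ that contains $\Theta(x-j\theta)$ lies in $U(x-j\theta,O(r))$.
\end{lem}

\begin{proof}
For an interval $I$, let $\Sigma(I)$ be the sector bounded by the internal and external rays at its endpoints. By \eqref{eq:cone}, $U(x,2r)\subset\Sigma(I)$ for an interval $I$ of length $O(r)$ whose endpoints are not in the grand orbit of $0$. The $j$th pullback of $U(x,2r)$ lies in $\Sigma(I-j\theta)$. So for $j=O(1/r)$ it has bounded degree. In this range the lemma follows from the distortion principle, applied to the arc $U(x,r)\cap\partial Z$.

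For larger $j$, fix a small constant $\epsilon$. Choose $j_1\ge1/r$ with $0\le j-j_1=O(1/r)$ such that $I_1=I-j_1\theta$ contains no $e_k$ with $k\le\epsilon/r$. The $j_1$th pullback lies in the part of $\Sigma(I_1)$ between the internal circle at height $-r$ and the equipotential $t=\epsilon/r$. The two external angles of $\Sigma(I_1)$ differ by $O(2^{-\epsilon/r})$. So, by \eqref{eq:cone}, the boundary of this region lies in $U(x-j_1\theta,O(r))$, and hence so does the region. Now apply the first case.
\end{proof}

\subsection{Boxes}
Put $K=\lfloor\varepsilon q/M\rfloor$, with $\varepsilon$ small. By quasisymmetry of $\Theta$, Lemma~\ref{lem:motion} applies at $\theta$, with $3K$ in place of $K$. It gives maps $h_j$ to the plane of $f=f_\tau$. The maps $h_0^{-1}h_j$ are uniformly quasiconformal and fix $c_1,\dots,c_{3K}$. Hence
\begin{equation}\label{eq:mismatch}
h_jU(x,r)\subset h_0U(x,O(r))\qquad\text{for }r\ge1/K .
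\end{equation}

Let $R_i$, $i\in\Z/q$, be the rays of $f$ that land at $\alpha$, with $f(R_i)=R_{i+1}$. The rotations by $p/q$ and $\theta$ have the same itineraries of length $q-1$. So the angle of $R_i$ is within $2^{1-q}$ of the angle of a ray of $f_\theta$ that lands at a point $\Theta(x_i)$, with $x_i=x_0+i\theta+O(1/q)$. Thus \eqref{eq:cone} holds for $h_0^{-1}R_i$ up to time $3K$.

A \emph{scale} is a power of two $k$ with $Ke^{-O(M)}\le k\le K/C_1$, where $C_1$ is a large constant. Cut the cycle of angles at its $5k$ longest complementary arcs. This divides the rays into \emph{clusters}. Each has $\asymp q/k$ rays and angular width less than $2^{-5k}$.

For each cluster choose a ray $R_i$ in it. Let $Q'\subset Q$ be the $h_0$-images of two hyperbolic balls of $\C\setminus\overline Z$ centered at $h_0^{-1}R_i(k)$. We call $Q$ a \emph{box}. By \eqref{eq:cone}, the two radii can be fixed so that:
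\begin{enumerate}[label=(Q\arabic*)]
\item The segments $R_i[k,2k]$ of the cluster lie well inside $Q'$.
\item The rays that meet $Q'$ at a time $s\le2k$ belong to $O(1)$ clusters. The box $Q$ contains their segments from time $s$ to time $4k+1$. It also contains the equipotential arcs that span these clusters at times in $[4k,4k+1]$.
\item Every point lies in $O(1)$ boxes of scale $k$. Boxes lie in $\{t>0\}$, and their $h_0$-preimages have height $\gtrsim1/k$.
\end{enumerate}

Let $Q_{i,j}$ be the pullback by $f^j$, along $R_i$, of the box of $R_i$.

\begin{lem}\label{lem:confine}
There is $T=T(k)\asymp K\log(K/k)$, with $T\ge K$, such that $Q_{i,j}\subset h_0U(x_{i-j},r_j)$, where
\[r_j=O\Big(\frac1{j+k}\Big)\ \text{ for }j\le K,\qquad r_j\le(Kk)^{-1/2}\ \text{ for }K\le j\le T .\]
\end{lem}

\begin{proof}
For $j\le K$, the set $h_j^{-1}Q_{i,j}$ is within bounded hyperbolic distance of a ray point with time $j+k$. So \eqref{eq:cone} and \eqref{eq:mismatch} apply.

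For $j\ge K$, consider the connected set $S_j=Q_{i,j}\cup R_{i-j}[K,j+2k]$. Suppose that $S_j\subset h_0U(x_{i-j},r)$, where $rK$ is at least a large constant, and let $n\le K$. The pullback of $S_j$ by $f^n$ lies in the $h_n$-image of one component of $f_\theta^{-n}U(x_{i-j},r)$. This component contains the point $h_0^{-1}R_{i-j-n}(K+n)$. That point is joined to $\Theta(x_{i-j-n})$ by a very short equipotential arc and the tail of a ray. By \eqref{eq:cone}, the $f_\theta^n$-image of this path lies in $U(x_{i-j},r)$. So the component is the one in Lemma~\ref{lem:pull}.

Using \eqref{eq:mismatch}, we get $S_{j+n}\subset h_0U(x_{i-j-n},Cr)$. By induction we can take $r_j=C^{j/K}/K$, after enlarging $C$. The lemma follows.
\end{proof}

\subsection{Counting critical pullbacks}
The critical orbit may enter the boxes. We show that this affects few rays. Say that $R_i$ is \emph{hit at time $j$} if $0\in Q_{i,j}$. Call $R_i$ \emph{bad at scale $k$} if it is hit at least twice.

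\begin{lem}\label{lem:bad}
The proportion of rays that are bad at scale $k$ is $O\big((k/T)\log M\big)$. It is zero if $T>t(\tau)+1$.
\end{lem}

\begin{proof}
Let $J$ be the set of times at which some ray is hit. If $j\in J$, then $c_j$ lies in a box. So $K<j\le t(\tau)+1$.

Let $j<j'$ be in $J$, with $R_{i'}$ hit at time $j'$. Then $c_j$ lies both in a box and in $Q_{i',j'-j}$. By Lemma~\ref{lem:confine} and (Q3),
\begin{equation}\label{eq:sparse}
j'-j=O(k)\qquad\text{or}\qquad j'-j>T .
\end{equation}

A ray cannot be hit twice by time $T$. Indeed, suppose that it is hit at times $j<j'\le T$. Then $j'-j=O(k)$, and $Q_{i,j}$ contains both $0$ and $c_{j'-j}$. In the chart these points are $\gtrsim1/k$ apart, which is much more than $(Kk)^{-1/2}$.

Fix $j\in J$. We count the rays whose second hit is at time $j$. The box of such a ray contains $c_j$, so there are $O(1)$ choices for the cluster. Given the cluster, $Q_{i,j-1}$ is the component of the preimage of the box that contains $c_1$, and it has degree two over the box. Span the cluster by an equipotential arc at a time in $[4k,4k+1]$, avoiding the critical orbit. This arc has two lifts in $Q_{i,j-1}$.

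Put $n=\min\{j-1,\lfloor q/2\rfloor\}$. If the pullbacks of $R_i$ and $R_{i'}$ meet the same lift, then the angles of $R_{i-n}$ and $R_{i'-n}$ differ by at most $2^{-5k-n}$. An arc of this length contains $O(q/n)$ angles of the cycle. So $O(q/j)$ rays have their second hit at time $j$. By \eqref{eq:sparse},
\[\sum_{j\in J,\ j>T}\frac1j\ \lesssim\ \frac kT\,\log M . \qedhere\]
\end{proof}

\subsection{The quotient torus}
Let $\Psi$ be the linearizing map at $\alpha$ in the logarithmic coordinate, so that
\[\Psi(\zeta+1)=\Psi(\zeta),\qquad\Psi(\zeta+\tau)=f(\Psi(\zeta)).\]
Lift $R_0$, starting from its end at $\alpha$, to a curve $\Gamma$ with $\Psi(\Gamma(s))=R_0(s)$. As in the proof of the classical inequality \cite{H},
\begin{equation}\label{eq:period}
\Gamma(s)-\Gamma(s+q)=q\tau-p .
\end{equation}

A \emph{piece of scale $k$} is an arc $\Gamma[u,u+k]$ with $u\in\Z$. The map $\Psi_u(\zeta)=\Psi(\zeta+(u-k)\tau)$ sends it to $R_{u-k}[k,2k]$. Call the piece \emph{good} if $R_{u-k}$ is not bad at scale $k$. In that case the pullbacks of the box are eventually univalent and converge to $\alpha$. So the component $\widetilde Q$ of $\Psi_u^{-1}(Q)$ that contains the piece has degree at most two over $Q$.

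\begin{lem}\label{lem:cover}
Some arc $\Gamma[u_0,u_0+q]$ is covered by $O(M\log^2M)$ good pieces.
\end{lem}

\begin{proof}
Choose $u_0\in\Z/q$ uniformly at random. Cover the arc by $O(M)$ consecutive pieces of the largest scale. Bisect every piece that is not good, and repeat. By Lemma~\ref{lem:bad}, the process stops at a scale with $\log(K/k)=O(M)$. The expected number of pieces of scale $k$ that are bisected is
\[\lesssim\frac qk\cdot\frac kT\log M\asymp\frac{M\log M}{\log(K/k)} .\]
The sum over all scales is $O(M\log^2M)$.
\end{proof}

The next lemma replaces the length--area step of the classical proof. Our disks may overlap, but the escape time limits how many of them can contain each other's centers. Related counting arguments appear in the landing theorems of \cite{EL,BL}.

\begin{lem}\label{lem:pack}
If $\Gamma[u_0,u_0+q]$ is covered by $n$ good pieces, then $|q\tau-p|^2\lesssim n|\Im\tau|$.
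\end{lem}

\begin{proof}
Let $\xi_\nu$ be the initial points of the pieces, and let $d_\nu$ be their diameters. By the Vitali lemma and \eqref{eq:period}, we can select pieces so that the disks $D(\xi_\nu,d_\nu)$ are disjoint and $|q\tau-p|\lesssim\sum d_\nu$. By (Q1) and the distortion principle, there is a constant $\epsilon>0$ such that the map $\Psi_u$ of each piece sends $D(\xi_\nu,2\epsilon d_\nu)$ into $Q'$.

Fix $r>0$. Consider the disks $D(\xi_\nu,\epsilon r)$ of the selected pieces with $d_\nu\ge r$, and all their translates by $\Z+\tau\Z$. We claim that they have bounded overlap.

Take those that contain a given point. Let $\xi$ be the center of one with the largest scale $k$. After a translation, $\xi=\Gamma(u)$. Let $\xi'$ be another center. By (Q3), on the doubled disk of a piece of scale $k'$, the function $t\circ\Psi$ drops by at most $k'$ from its value at the center. Applying this to both disks gives $|t(\Psi(\xi'))-u|\le k$. So $\Psi_u(\xi')\in Q'$ is a point of one of the rays $R_i$, with time at most $2k$.

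By (Q2), the translate of $\Gamma$ through $\xi'$ meets a lift to $\widetilde Q$ of one of $O(1)$ spanning arcs. Each arc has at most two lifts. Suppose that two translates meet the same lift. Pulling back $q-5k+1$ times, we find two rays of the cycle whose angles differ by at most $2^{-q-1}$. So the rays coincide, and then so do the two translates. Hence only $O(1)$ translates of $\Gamma$ occur. Each carries at most two of our centers, since the selected disks are disjoint and the times lie in an interval of length $2k$. This proves the claim.

The torus has area $|\Im\tau|$. So $O(|\Im\tau|/r^2)$ of the selected pieces have $d_\nu\ge r$. In other words, the $\nu$th largest diameter is $\lesssim\sqrt{|\Im\tau|/\nu}$. Now sum over $\nu\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thick}]
Combine Lemmas~\ref{lem:cover} and~\ref{lem:pack} with $|\Im\tau|\le|\tau-p/q|$.
\end{proof}

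\section{Near-parabolic levels}\label{s:parab}

Let $p'/n$ be a Farey neighbor of $p/q$ with $n<q$. By symmetry we assume that $p'/n<p/q$. Put
\[a=\frac qn,\qquad\sigma=\frac1{n(n\tau-p')},\]
so that $\sigma=a$ at $\tau=p/q$.

\begin{thm}\label{thm:parab}
There are absolute constants $A$ and $\mathbf R$ such that, if $a\ge A$, then $|\sigma-a|<\mathbf R$ on $\WW_{p/q}$. In particular, $|\tau-p/q|=O(1/q^2)$ there.
\end{thm}

We describe the parabolic map in \S\ref{ss:petals}, and the passage through the gate in \S\ref{ss:gate}. In \S\ref{ss:trap} we show that a ray of the cycle cannot land at $\alpha$ when $|\sigma-a|=\mathbf R$.

\subsection{Uniform petals}\label{ss:petals}
Let $f_*=f_{p'/n}$ and $F_*=f_*^n$. Let $U_j$, $j\in\Z/n$, be the components of the immediate basin, with $0\in U_0$. Normalize the attracting Fatou coordinate by $\Phi\circ f_*=\Phi+1/n$ and $\Phi(0)=0$. On each $U_j$ it is a branched covering of $\C$ with simple critical points. Its critical values are non-positive and spaced by $1$. Up to a bounded translation and a conformal change of variable, this covering does not depend on $p'/n$. Let $\Xi^+_j$ be its principal inverse branch on $\C\setminus(-\infty,0]$.

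Each of the $n$ rays $R$ that land at $\alpha$ has an entire repelling Fatou parametrization $\Xi^-=\Xi^-_R$. We normalize it by $\Xi^-(-s/n)=R(s)$ for large integers $s$. Let $J_m$ be the limit of the closed arc of angles of the wake $W_m$ of $f_\theta$, as $\theta\downarrow p'/n$.

\begin{lem}\label{lem:petals}
There is an absolute constant $C_0$ such that:
\begin{enumerate}[label=(\roman*)]
\item the ray $R$ lifts under $\Xi^-$ to a curve $s\mapsto-s/n+O(1)$;
\item on each half-plane $\pm\Im w>C_0$ we have $\Xi^-(w)=\Xi_j^+\big(w+b+O(e^{-2\pi|\Im w|})\big)$, where $U_j$ is the adjacent component and $b=O(1)$ is a constant;
\item if $\Re w<-C_0$, then $\Xi^-$ is univalent on $D(w,|w|/C_0)$, and $\Xi^-(w)$ is not postcritical;
\item for $m\ge C_0n$, the points with angle in $J_m$ and $t\ge m+1$ lie in $\Xi_R^-D(-m/n,C_0)$ for one of the rays $R$.
\end{enumerate}
\end{lem}

\begin{proof}
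Let $\theta$ tend to $p'/n$ from one side, with the next partial quotient tending to infinity and all later ones equal to $1$. Call an arc of combinatorial length $|n\theta-p'|$ a \emph{cell}. Rescale the chart of \S\ref{ss:charts} so that $\Theta(i)=c_{in}$ and $\Theta(-i)=e_{in}$ for integers $i\ge0$. By Theorem~\ref{thm:input}(a), it is uniformly quasiconformal on disks of bounded radius centered on $\R$.

We claim that for every $N$ there is $i=O_N(1)$ such that $\Theta$ is quasiconformal on $D(-i,N)$ with an absolute constant. Let $I\ni e_0$ be the interval of $\partial\HH$ between consecutive critical values of $f_\theta^n$. Rescale it to length $1$. Its end cells have length $\asymp1$. The branch $g$ of $f_\theta^{-n}$ that is real on $I$ is univalent on the slit plane. So $|g''|=O(1)$ away from the ends of $I$. Since $g(x)-x$ does not vanish, this gives $|g'(x)-1|^2\lesssim|g(x)-x|$ there. One of the first $i_0$ cells $[e_{in},e_{(i+1)n}]$ has length at most $1/i_0$. If $i_0\gg N^2$, then all cells within $10N$ steps of it have almost the same length. The claim follows.

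Let $\delta=|e_{in}-e_{(i+1)n}|$, measured in the $z$-plane. Take a ray that lands in the middle of $I$, in the combinatorial sense. By Theorem~\ref{thm:rays}, its segment with times in $[in,(i+2)n]$ is within $O(\delta)$ of $e_{in}$. So is the boundary of $W_{in}\cap\{t\ge in+1\}$, and hence the whole of this set. These constants do not depend on $N$.

Pass to a limit along a subsequence. The ray converges to a periodic ray $R$ of $f_*$. We obtain a round disk $\Delta$ around $e_{in}$ that is free of postcritical points. Its radius is $N'\delta$, where $N'\to\infty$ as $N\to\infty$. The branch of $F_*^{-1}$ on $\Delta$ that sends $e_{in}$ to $e_{(i+1)n}$ has derivative $\asymp1$. So its image covers a disk of radius $\asymp N'\delta$, on which $F_*$ is injective. Hence it is also the branch along $R$. Pulling $\Delta$ back along $R$, we see that $\Xi^-$ has a univalent inverse $\Phi^-$ on $\Delta$, with derivative $\asymp1/\delta$ on the central half. This gives (i) and, by further pullbacks, (iv).

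On the half-plane that corresponds to $Z$, the limit of $\Theta$ is bounded and univalent, and it conjugates $w+1$ to $F_*$. Its image lies in $U_0$, since it accumulates on $c_n$. The maps $\Phi\circ\Theta$ and $\Phi^-\circ\Theta$ extend univalently to this half-plane and commute with $w+1$. By Koebe, on $|\Im w|\ge1$ each has the form $w+\mathrm{const}+O(e^{-2\pi|\Im w|})$. The second constant is bounded, as we see near $w=-i$. The first is bounded, as we see near a large fixed positive integer, where $\Phi$ is almost affine on the scale of a cell. The two sides of $p'/n$ give the upper and the lower half-plane. This proves (ii).

Take $N$ so large that the half-plane $\Re w\le-i$ is covered by the two half-planes of (ii) and the integer translates of the central part of $\Phi^-(\Delta)$. There $\Xi^-$ has no critical points and omits the postcritical set. The function $w\,(\Xi^-)''/(\Xi^-)'$ is bounded near infinity. By Koebe and (ii), it is $O(1)$ on the boundary line, and hence inside. This gives (iii).
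\end{proof}

For large $r$, glue the $n$ attracting and $n$ repelling charts along the half-planes in (ii). Keep the part outside the squares $\max\{|\Re w|,|\Im w|\}<r$, adjust the boundary by $O(1)$ at the seams, and add the point $\alpha$. We obtain a closed disk $V(r)$ with a holomorphic immersion $\iota\colon V(r)\to\C$. In the coordinate $w$, its boundary goes $n$ times around the square.

The map $f_*$ sends $V(r)$ into $V(r-O(1))$. Moreover, $\iota V(r)$ is uniformly bounded, since $F_*'$ is close to $1$ there. We fix a large $r_0$ and put $V=V(r_0)$. Then $\iota V(r_0/2)\subset\{t\ge1\}$. Also, $-\iota V(r_0/2)$ contains no postcritical point. Indeed, if $z\in\iota V(r_0/2)$ and $f_*(z)$ is postcritical, then by (iii) so is $z$; and the critical orbit is not preperiodic.

Let $R^0$ be the periodic ray of angle $\phi_+(p'/n)/2$. From now on, $\Xi^-$ is its chart. The angle of $-R^0$ is an endpoint of $J_0$. Let $g_m$ be the branch of $f_*^{-m}$ that takes $-R^0$ to the ray at the corresponding endpoint of $J_m$.

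\begin{lem}\label{lem:far}
Let $m/n$ be large, and let $R$ be as in Lemma~\ref{lem:petals}(iv). Then $g_m\circ(-\iota)$ continues holomorphically to $V$, with values in $\Xi_R^-D(-m/n,O(1))$.
\end{lem}

\begin{proof}
The continuation exists because $-\iota V$ contains no postcritical point. Let $\delta=|(\Xi_R^-)'(-m/n)|$. By Lemma~\ref{lem:petals}(iii) and the maximum principle, it is enough to show that the image of $\partial V$ is within $O(\delta)$ of $\Xi_R^-(-m/n)$.

Let $S\ni0$ be the sector between periodic rays. The closed wedge $-(\C\setminus S)$ is free of postcritical points, and its angles lie in $J_0$. So Lemma~\ref{lem:petals}(iv) bounds the $g_m$-image of its part in $\{t\ge1\}$. This accounts for $\partial V$ outside $S$. The rest of $\partial V$ is covered by a chain of $O(1)$ disks, on whose doubles our map is univalent. The chain starts at a segment of $R^0$ of definite relative size, whose image has diameter $O(\delta)$. The Koebe theorem completes the proof.
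\end{proof}

\subsection{The gate}\label{ss:gate}
We will choose a constant $d$, and then $\mathbf R\gg d$. Fix an integer $s_0\equiv q+1\pmod n$ with $\mathbf R\le s_0/n<\mathbf R+1$. From now on $|\sigma-a|=\mathbf R$, $f=f_\tau$ and $F=f^n$. We write $o(1)$ for quantities that tend to zero as $a\to\infty$, uniformly in $p'/n$.

By the Koebe theorem in the components $U_j$, Lemma~\ref{lem:motion} applies at $p'/n$, with $K=s_0+2n$. The maps $h_j$ have dilatation $1+O_{\mathbf R}(1/a)$. Put $h=h_1$. We immerse $V$ in the plane of $f$ by $h\circ\iota$, and give it the induced complex structure. A path or set is \emph{in $V$} if it comes with a lift to $V$. Put
\[\Delta=h\,\Xi^-D(-s_0/n,d).\]

\begin{lem}\label{lem:gate}
Let $a$ be large, and exclude finitely many $\tau$. Then there is $j$ with the following property. The backward $F$-orbit of $h\Xi^-(w)\in\Delta$ along the repelling chart continues in $V$, holomorphically in the initial point, as long as $\Re(w-i+\sigma)\ge\mathbf R$. Here $i$ is the number of steps. When $\mathbf R\le\Re(w-i+\sigma)\le3\mathbf R$, the orbit is at
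\[h\,\Xi_j^+\big(w-i+\sigma+O(1)\big),\]
where $O(1)$ is absolute.
\end{lem}

\begin{proof}
We compare $F$ with a flow, in the spirit of \cite{DES,Ou}. Let $\rho=a^{\epsilon}$, with $\epsilon$ small.

Near each $U_j$, normalize both planes affinely by two consecutive postcritical points in it. By Koebe and Lemma~\ref{lem:petals}, on $r_0/2\le|w|\le20\rho$ the adjacent charts are bounded by $\rho^{O(1)}$, and their derivatives are at least $\rho^{-O(1)}$. On this region the maps $h_j$ differ from the identity by $\rho^{O(1)}/a$. So in these charts $F(w)=w+1+O(a^{-1/2})$.

Put $P(z)=F(z)-z$. There is a constant $\epsilon'>0$ such that
\[|P'(z+uP(z))|\lesssim1/\rho\qquad\text{for }|u|\le\epsilon'\rho\]
on $\partial V(\rho)$. By the maximum principle, this holds on all of $V(\rho)$.

Let $\nabla\varphi=\varphi\circ F-\varphi$, and consider the interpolating vector field (compare \cite{GV})
\[X=\sum_{l=1}^k\frac{(-1)^{l-1}}l\,\nabla^l(\mathrm{id}).\]
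If we rescale the disk $D(z,\epsilon'\rho|P(z)|)$ to $\D$, then $F$ becomes $O(1/\rho)$-close to the identity. Expanding in this small quantity, we see that $X=P\,(1+O(1/\rho))$, and that the time-one map of $X$ is $F+O_k(\rho^{-k}|P|)$. Fix $k>2/\epsilon$. Then, in the flat metric $|dz/X|$, orbits of $F$ follow the flow for time $2a$ with total error $o(1)$.

By continuity from the parabolic parameter, $X$ has $n+1$ zeros in $V(\rho)$. They are $\alpha$ and the $n$-cycle $\beta_1,\dots,\beta_n$ that bifurcates from it. They are simple except for finitely many $\tau$. In the collar $V(\rho)\setminus V(10\rho)$, the flat coordinate is $w+\mathrm{const}+o(1)$. So Lemma~\ref{lem:petals}(ii) gives $\oint_{\partial V(\rho)}dz/X=O(n)$. The integral around $\alpha$ is $n(\sigma+o(1))$. The points $\beta_l$ have equal multipliers, so the integral around each of them is $-\sigma+O(1)$.

Thus each $\beta_l$ is the end of a maximal flat half-cylinder, foliated by almost horizontal closed geodesics of period $\sigma+O(1)$. These cylinders are disjoint. The boundary geodesic of each touches $\partial V(\rho)$, necessarily within $O(1)$ of a horizontal side. The cylinder then contains the part of the collar that faces this side, at heights between $2\rho$ and $10\rho$ in absolute value. All cylinders lie on the same side of the flow, so they all touch sides of the same kind, say bottom sides. There are $n$ cylinders and $n$ bottom sides, so the correspondence is a bijection.

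Take the cylinder of the bottom side adjacent to the chart $\Xi^-$, and its closed geodesic near height $-5\rho$. Delete the part with $|\Re w|<2\rho$ that passes under this side. The remaining segment joins the repelling chart to an attracting one. Slide it upward by $6\rho$. We claim that it stays in $V(\rho)$.

A first contact with the boundary would be at a bottom side. The point at distance $8\rho$ below the contact would then lie both in our cylinder and in the cylinder of that side. So it is the same side. But the cylinder is embedded, and the part under this side was deleted. This proves the claim.

We obtain a flat strip that joins the two charts at all heights $|\Im w|\le\rho/2$. Along it their coordinates differ by $\sigma+O(1)$. The lemma follows.
\end{proof}

\subsection{The trap}\label{ss:trap}
Assume also that $\tau\in\WW_{p/q}$. We keep the name $R^0$ for the ray of $f$ with the same angle. Let $\gamma$ be the ray of $f$ with angle $\phi_-(p/q)/2$. Then $-\gamma$ is periodic and lands at $\alpha$.

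Define the \emph{tube} to be the set of points with time $s\in[s_0,q+1]$ and angle within $2^{1-s}$ of the angle of $R^0$. It is well defined because $t(\tau)>q$. By \eqref{eq:gap}, it contains $\gamma[s_0,q+1]$. Let $S_0$ be its part with $s\le s_0+n$. By Lemma~\ref{lem:petals}(i) and Koebe, $S_0$ has diameter $O(1)$ in the chart $h\Xi^-$. The rest of the tube is covered by the pullbacks of $S_0$ along $R^0$.

\begin{lem}\label{lem:transport}
There is a hyperbolic ball $\KK\subset U_j$ of absolute radius, centered at the critical point of $F_*$, such that the following holds when $\mathbf R\gg d$ and $a$ is large.
\begin{enumerate}[label=(\roman*)]
\item The path $\gamma[s_0,q+1]$ lies in $V$, except possibly for one subarc in $h(\KK)$. This subarc is homotopic to a path in $V$, with fixed endpoints and avoiding $-c_1,\dots,-c_{s_0}$.
\item If $S$ is connected and $S_0\subset S\subset\Delta$, then the pullback of $S$ by $f^{q+1-s_0}$ along $R^0$ lies in $V$, compatibly with (i).
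\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{lem:gate} carries the tube and the set $S$ through $V$ to the attracting chart. There $F$ is $o(1)$-close to a translation on a large rectangle. So it has an exact Fatou coordinate that is $o(1)$-close to $\Phi\circ h^{-1}$ \cite{Sh}. Normalize it on the critical orbit and pull it back. On any fixed compact part of $U_j$, this gives a conformal conjugacy from $F_*$ to $F$ that is $o(1)$-close to $h$. We use it to follow the remaining $O(\mathbf R)$ pullbacks in $U_j$.

At time $s$ the tube has $\Phi=\sigma-s/n+O(1)$. The last pullback of $S$ has $\Phi=\sigma-a+O(d)$. If $\Re(\sigma-a)\ge\mathbf R/2$ or $|\Im\sigma|\ge\mathbf R/2$, then everything stays in the chart $\Xi_j^+$ and in $V$. So assume that $\Re(\sigma-a)\le-\mathbf R/2$.

The ray $R^0$ projects to an essential simple closed curve in the attracting cylinder $\C/\Z$. The projection of the tube avoids the projection of the critical orbit. Indeed, a point $c_l$ in the tube would have escape time $n\Re\sigma-l+O(n)$, whereas $t(c_l)>q-l$.

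If $|\Im\sigma|\ge2r_0$, the tube stays in $V$. Otherwise, push the closed curve to the circle $\Im w=\pm3r_0$, on the side that does not contain the critical orbit. Each point of the curve is joined to this circle, on that side, by a path whose lift to $\C$ has diameter $O(1)$: follow the curve to its highest or lowest point, and then go vertically. By the distortion principle, these paths lift to paths of bounded hyperbolic diameter in $U_j$. So the tube stays within bounded distance of the line $\Lambda=\Xi_j^+\{\Im w=\pm3r_0\}\subset V$. Moreover, $\gamma$ is homotopic to $\Lambda$ in the complement of the grand orbit of the critical point.

Far along the attracting end of $\Lambda$, a hyperbolic ball of fixed radius lies in the attracting chart, and so in $V$. Far along the repelling end, it lies in the repelling chart, and so in $V$. To see the latter, note that the repelling Fatou coordinate extends univalently to $U_j\setminus\Xi_j^+(0,\infty)$, and apply Koebe together with Lemma~\ref{lem:petals}(ii). This proves (i).

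For (ii), if $|\Im\sigma|\gg d+r_0$, then the pullbacks of $S$ stay in the chart $\Xi_j^+$ and in $V$. Otherwise the last pullback has hyperbolic diameter $O_d(1)$, by the distortion principle. It lies within distance $O_d(1)$ of a point of one of the two lines $\Lambda$ with $\Re w\le-\mathbf R/3$. So it lies in $V$ if $\mathbf R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parab}]
The set $\WW_{p/q}$ is open and connected, and it accumulates on $\sigma=a$. So it is enough to exclude $|\sigma-a|=\mathbf R$, for $\tau$ outside a finite set.

Put $m=s_0-1$ and $\Gamma=f^{q+1-s_0}(\gamma)$. Then $\Gamma$ is a ray that lands at $\alpha$, and
\[\Gamma(s_0)\in S_0,\qquad f^m(\Gamma(s))=-\gamma(s-m).\]
No fraction with denominator less than $q$ lies strictly between $p'/n$ and $p/q$. So the first $m+1$ binary digits of the angles that bound $W_m$ do not change as $\theta$ runs between these two fractions. Hence $h_{m+1}^{-1}\Gamma$ is the lift of $-h^{-1}\gamma$ under $f_*^m$ that starts with the branch $g_m$. The ray $R$ in Lemma~\ref{lem:far} is $R^0$, because $\Gamma(s_0)\in S_0$.

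Let $l\ge1$, and suppose that $\gamma[q+1,lq+1]$ lies in $V$. This holds trivially for $l=1$. We claim that $\Gamma[s_0,s_0+lq]\subset\Delta$. Consider the lift of $-h^{-1}\gamma[1,lq+1]$, in three parts.
\begin{itemize}
\item Up to time $s_0$, the path is $o(1)$-close to $-R^0$ in the basin of infinity. Its lift lies in $\Xi^-D(-m/n,O(1))$, by Lemma~\ref{lem:petals}(iv).
\item The parts in $V$ are lifted by the map of Lemma~\ref{lem:far}. This is also true after the exceptional subarc, by the homotopy in Lemma~\ref{lem:transport}(i).
\item The exceptional subarc lies in $-\KK$, and a definite neighborhood of $-\KK$ contains $O(1)$ postcritical points. We may assume that $\KK$ contains a definite arc in $V$ that starts at the beginning of the subarc. The lift of this arc is controlled by Lemma~\ref{lem:far}. By the distortion principle, the lift of the subarc obeys a bound of the same form.
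\end{itemize}
All these constants are absolute, and $h_{m+1}=h+o(1)$ in this chart. This fixes $d$ and proves the claim.

Now apply Lemma~\ref{lem:transport}(ii) to $S=S_0\cup\Gamma[s_0,s_0+lq]$. It shows that $\gamma[q+1,(l+1)q+1]$ lies in $V$. By induction, $\Gamma[s_0,\infty)\subset\Delta$. But $F$ has no fixed point in $\overline\Delta$. So $\Gamma$ does not land at $\alpha$, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

By the maximum principle, it is enough to bound $\tau$ on $\partial\WW_{p/q}$. Theorem~\ref{thm:parab} controls the part near the root. It also supplies the starting point from which Theorem~\ref{thm:thick} is applied.

\subsection{The choice of constants}
Let $A\ge2$ be an integer as in Theorem~\ref{thm:parab}. We choose $M$ so that $M^2$ exceeds both $2C(A)M\log^2M$ and the constant in \eqref{eq:near}. Then we take $N_0=N_0(A,M)$. All these constants are absolute.

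The function $\tau$ maps the universal cover of $\C\setminus\mathcal M$ into the lower half-plane. So, by the Schwarz lemma, $\tau$ moves by a bounded hyperbolic distance along a parameter equipotential arc with escape time $t$ and angular length $O(2^{-t})$. We call such an arc \emph{short}.

\subsection{Near the root}
Let $\tau$ lie on a boundary ray of the $p/q$-wake, with $t=t(\tau)\ge(A+1)q$. On the side of this ray there is a Farey neighbor $\tilde p/\tilde q$ of $p/q$ with $\tilde q\le t<\tilde q+q$. In particular, $\tilde q\ge Aq$. By \eqref{eq:gap}, a short arc joins $\tau$ to $\overline{\WW_{\tilde p/\tilde q}}$. Theorem~\ref{thm:parab} gives $|\tau-\tilde p/\tilde q|\lesssim1/\tilde q^{\,2}$. Therefore
\begin{equation}\label{eq:near}
\Big|\tau-\frac pq\Big|\lesssim\frac1{q\,t}.
\end{equation}

\subsection{Away from the root}

\begin{lem}\label{lem:away}
On the part of $\partial\WW_{p/q}$ where $t(\tau)\le(A+1)q$, we have $|\tau-p/q|\lesssim1/q^2$.
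\end{lem}

\begin{proof}
Write $p/q=[0;a_1,\dots,a_N]$ with $a_N\ge2$. There are three cases.

Suppose that $N\ge N_0$ and that the last $N_0$ partial quotients are at most $A$. By \eqref{eq:near}, $q^2|\tau-p/q|<M^2$ at the points of the two boundary rays with $t=(A+1)q$. By Theorem~\ref{thm:thick} and continuity, this quantity takes no value in $(M^2/2,M^2)$ on the rays for $q\le t\le(A+1)q$. So it stays below $M^2$ on both segments. The remaining part of the boundary is a short arc.

Suppose next that one of the last $N_0$ partial quotients exceeds $A$, and let $a_m$ be the last such. Then $q\asymp q_m$. If $m=N$, apply Theorem~\ref{thm:parab}. Otherwise $p/q$ lies between the Farey neighbors
\[[0;a_1,\dots,a_m]\qquad\text{and}\qquad[0;a_1,\dots,a_m+1].\]
Theorem~\ref{thm:parab} applies to both. Consider the domain bounded by the facing rays of their wakes, the short arc between these rays at $t=q_m+q_{m-1}$, and an arc of the cardioid. It contains $\WW_{p/q}$. On its boundary, $\tau$ is within $O(1/q_m^2)$ of $p/q$. By the maximum principle, the same holds inside.

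In the remaining case $q$ is bounded, and so is $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:near} and Lemma~\ref{lem:away}, we have $|\tau-p/q|\lesssim1/(q\,t(\tau))$ on all of $\partial\WW_{p/q}$. By Lemma~\ref{lem:noescape}, $|\Im\tau|\gtrsim1/t(\tau)^2$. So the inequality of the theorem holds on the boundary. It says that $\tau$ lies in a round disk, and therefore it also holds inside.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limbs}]
Let $\lambda_0=e^{2\pi ip/q}$. Then
\[c(\lambda)-c(\lambda_0)=\tfrac14(\lambda-\lambda_0)(2-\lambda-\lambda_0).\]
By Theorem~\ref{thm:main}, $|\lambda-\lambda_0|\lesssim1/q^2$ on $L_{p/q}$. So, for large $q$,
\[|2-\lambda-\lambda_0|\asymp|1-\lambda_0|\asymp\min(p,q-p)/q\]
there. This gives the upper bound. The limb contains a center of period $q$, and by Lemma~\ref{lem:center} it satisfies $|\lambda-\lambda_0|\gtrsim1/q^2$. This gives the lower bound. The finitely many remaining limbs only affect the constant.
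\end{proof}

\end{document}
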